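\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{Finitely Presented Contracting Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the self-similar structure of $\Z^d$ to a bundle whose fibers are blowups of a finite set. We prove in this way that a finitely presented contracting group need not be virtually nilpotent, even if it is the iterated monodromy group of an expanding covering map. We also show that a contracting group with $d$-dimensional limit space is virtually nilpotent as soon as it is of type $\FP_{d+1}$, and that type $\mathrm{F}_d$ is not enough for any $d\ge1$.
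\end{abstract}

\maketitle

\section{Introduction}

Our aim is to decide whether a finitely presented contracting self-similar group must be virtually nilpotent, and to find the finiteness condition that does force this conclusion. By Gromov's theorem \cite{Gro}, a closed manifold with an expanding map has a virtually nilpotent fundamental group. Nekrashevych \cite{Nek05,Nek22} showed that expanding maps of much more general spaces are encoded by contracting groups, and the question above is usually attributed to him. The evidence has pointed to a positive answer. Bartholdi \cite{Bar} proved that finitely generated contracting regular branch groups are not finitely presented, and Benli, Grigorchuk and de la Harpe \cite{BGH} showed for many contracting groups that every finitely presented cover contains a nonabelian free group.

The answer is nevertheless negative. Our construction resembles that of Ionescu and Kumjian \cite{IK}, who assembled Strichartz's blowups \cite{Str} of a fractal into a bundle over a sequence space. They lifted the shift to this bundle by the formula $(x,a)\mapsto(\sigma(x),F_{x_1}(a))$ and obtained a system of the same kind as the one on the base. We take for the $F_r$ additive maps of a $\Z^d$-module $A$, and for the fractal a finite subgroup whose blowups fill $A$. Our maps are not invertible, but a similar formula lifts the contracting action of $\Z^d$ to one of $A\rtimes\Z^d$. The freedom to choose the fiber is what allows us to reach finitely presented groups.

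We prove that for every $d\ge1$ there is a locally expanding self-covering of a compact, connected, locally connected metric space of dimension $d$ whose iterated monodromy group is of type $\mathrm{F}_d$ and has exponential growth (Theorem~\ref{thm:example} and Corollary~\ref{cor:sharp}). For $d\ge2$ these contracting groups are finitely presented. In the other direction, we prove that every contracting group of type $\FP_{d+1}$ whose limit space has dimension at most $d$ is virtually nilpotent (Theorem~\ref{thm:nilpotent}). In particular, contracting groups of type $\FP_\infty$ are virtually nilpotent. The two results determine the exact threshold in every dimension.

The groups in our examples are well known as abstract groups. They go back to Baumslag \cite{Bau}, and their finiteness properties are due to Kochloukova \cite{Koc} and Bux \cite{Bux}. They have self-similar actions by affine maps of power series, which are not contracting \cite{BNW}. Other self-similar actions of metabelian groups appear in \cite{DS,KS}, and actions of metabelian groups with orbits of polynomial growth are studied in \cite{LM}. Our maps $F_r$ are Cartier operators, and the estimate showing that they contract is the one behind Christol's theorem \cite{Chr}. The proof of Theorem~\ref{thm:nilpotent} uses simplicial approximations of the limit space in the spirit of \cite{Nek14}, and it ends with a variant of Franks's growth argument for expanding maps (see \cite{Gro}).

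Section~\ref{sec:lifts} recalls what we need about contracting groups and contains the general lifting theorem. Both main results are proved in Section~\ref{sec:finiteness}. In Section~\ref{sec:examples} we write out a finitely presented example explicitly and compare it with wreath products.

\section{Contracting groups and their lifts}
\label{sec:lifts}

Here we show that an additive iterated function system on a $\Z^d$-module $A$ gives, under suitable hypotheses, a contracting action of $A\rtimes\Z^d$ whose limit space has dimension at most $d$. We first fix notation, following \cite{Nek05}.

Let $X$ be a finite alphabet with at least two letters and let $X^*$ be the set of finite words. An action of a group $G$ on $X^*$ is \emph{self-similar} if it preserves length and there are elements $g|_x\in G$, called \emph{sections}, such that
\[
g(xw)=g(x)\,g|_x(w)\qquad\text{and}\qquad (gh)|_x=g|_{h(x)}\,h|_x
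\]
for $g,h\in G$, $x\in X$ and $w\in X^*$. Sections at words are defined by $g|_{vw}=(g|_v)|_w$. The action is \emph{self-replicating} if it is transitive on $X$ and $g\mapsto g|_x$ maps the stabilizer of some letter $x$ onto $G$. Let $\St(n)$ be the kernel of the action on $X^n$. It is a normal subgroup of finite index, and $g\mapsto g|_u$ is a homomorphism on $\St(n)$ for each $u\in X^n$.

Self-similar actions arise as follows. Let $H\le G$ have finite index, let $\phi\colon H\to G$ be a homomorphism, and let $X\subset G$ be a transversal for $G/H$. If $gx=yh$ with $x,y\in X$ and $h\in H$, set $g(x)=y$ and $g|_x=\phi(h)$.

A \emph{contracting group} is a group $G$ with a faithful self-similar action and a finite set $\cN\subset G$ such that, for each $g\in G$, we have $g|_v\in\cN$ for all sufficiently long words $v$. Let $X^{-\omega}$ be the compact space of left-infinite words. Two points $(\cdots x_2x_1,g)$ and $(\cdots y_2y_1,h)$ of $X^{-\omega}\times G$ are \emph{equivalent} if there is a sequence $(g_k)_{k\ge0}$ in $G$, taking finitely many values, such that $g_0g=h$ and
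\begin{equation}\label{eq:chain}
g_k(x_k)=y_k,\qquad g_k|_{x_k}=g_{k-1}\qquad\text{for all } k\ge1.
\end{equation}
The quotient space is denoted by $\cX$, and the class of $(\xi,g)$ by $[\xi,g]$. The group acts on the right by $[\xi,g]h=[\xi,gh]$. The \emph{limit space} is $\cJ=\cX/G$, that is, the quotient of $X^{-\omega}$ by the relation \eqref{eq:chain}. We use the following results of Nekrashevych (see \cite[Chapters 3 and 5]{Nek05} and \cite{Nek22}).
\begin{enumerate}
\item[(N1)] The space $\cX$ is locally compact and metrizable, and $G$ acts on it properly. The space $\cJ$ is compact and metrizable, and its covering dimension is finite.
\item[(N2)] If $G$ is finitely generated and self-replicating, then $\cX$ and $\cJ$ are connected and locally connected. If moreover $G$ acts freely on $\cX$, then deleting the letter $x_1$ induces a covering map $\cJ\to\cJ$ of degree $|X|$. This map is locally expanding for a suitable metric, and its iterated monodromy group is $G$.
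\end{enumerate}

Fix a prime $p$ and an integer $d\ge1$. Let $A$ be a finitely generated $\F_p[\Z^d]$-module, and write $T^q$ for the action of $q\in\Z^d$. Let $C\colon A\to A$ be an additive map such that
\begin{equation}\label{eq:C}
CT^{pq}=T^qC\qquad\text{for all } q\in\Z^d.
\end{equation}
Put $W=\{0,\dots,p-1\}^d$ and $F_r=CT^{-r}$ for $r\in W$. For a word $w=w_1\cdots w_n$ over $W$ write $F_w=F_{w_n}\circ\dots\circ F_{w_1}$. Suppose that $K\le A$ is a finite subgroup with $F_r(K)\subset K$ for all $r$. As in \cite{IK}, the \emph{blowup} of $K$ at an infinite word $w\in W^\infty$ is the increasing union
\[
L(w)=\bigcup_{n\ge0}F_{w_1\cdots w_n}^{-1}(K).
\]
Let $I\subset A$ be a submodule of finite index. We call $(A,C,K,I)$ a \emph{lifting system} if
\begin{enumerate}
\item[(a)] $L(w)=A$ for every $w\in W^\infty$;
\item[(b)] $\bigcap_{r\in W}\ker F_r=0$;
\item[(c)] $I\cap K=0$ and $C(I)=A$.
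\end{enumerate}

\begin{Lemma}\label{lem:uniform}
Suppose that {\rm(a)} holds. For each $a\in A$ we have $F_w(a)\in K$ for all sufficiently long finite words $w$.
\end{Lemma}

\begin{proof}
The sets $\{w\in W^\infty: F_{w_1\cdots w_n}(a)\in K\}$ are open, increase with $n$, and cover the compact space $W^\infty$. So one of them is the whole space.
\end{proof}

\begin{Theorem}\label{thm:lift}
Let $(A,C,K,I)$ be a lifting system. Then $G=A\rtimes\Z^d$ is a finitely generated, self-replicating contracting group. It acts freely on $\cX$, and $\dim\cJ\le d$.
\end{Theorem}

\begin{proof}
The product in $G$ is $(a,q)(b,r)=(a+T^qb,q+r)$, and $G$ is finitely generated because the module $A$ is. Let $H=I\rtimes p\Z^d$ and define $\phi(a,pq)=(Ca,q)$. This is a homomorphism by \eqref{eq:C}, and it is onto by (c). Choose an $\F_p$-subspace $B$ with $A=B\oplus I$, and let $\beta\colon A\to B$ be the projection. Then $X=B\times W$ is a transversal for $G/H$, and we obtain a self-replicating action. If $g=(a,q)$ and $x=(b,r)$, then
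\begin{equation}\label{eq:recursion}
g(x)=(b',r'),\qquad g|_x=\bigl(F_{r'}(a+T^qb-b'),\,q'\bigr),
\end{equation}
where $b'=\beta(a+T^qb)$ and $q+r=r'+pq'$ with $r'\in W$. In particular, if $r'=r$ then $q=pq'$. Also, $(a,0)$ fixes $(b,r)$ if and only if $a\in I$, and in that case its section is $(F_r(a),0)$.

We first prove that the action is faithful. Suppose that $(a,q)$ acts trivially. Then so do all its sections. Thus $q$ is divisible by every power of $p$, so $q=0$, and $F_w(a)\in I$ for every finite word $w$. By Lemma~\ref{lem:uniform} and (c), there is $n$ such that $F_w(a)=0$ for all $w\in W^n$. Applying (b) $n$ times gives $a=0$.

We next prove that it is contracting. In \eqref{eq:recursion} we have $q'_i=\lfloor(q_i+r_i)/p\rfloor$. Hence $|q_i'|<|q_i|$ if $|q_i|\ge2$, and $|q'_i|\le1$ otherwise. So it suffices to consider elements $(a,q)$ with $q$ in $Q_0=\{-1,0,1\}^d$. Let $K'$ be the subspace spanned by $K$ and all the vectors $F_w(T^qb)$, where $q\in Q_0$, $b\in B$, and $w$ is a finite, possibly empty, word. It is invariant under every $F_r$, and it is finite by Lemma~\ref{lem:uniform}. By \eqref{eq:recursion} and induction, the section of $(a,q)$ at a word of length $n$ belongs to $(F_w(a)+K')\times Q_0$ for some $w\in W^n$. For large $n$ this set is $K'\times Q_0$, so we may take $\cN=K'\times Q_0$.

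To see that $G$ acts freely on $\cX$, suppose that $[\xi,g]h=[\xi,g]$. Then there are $g_k=(a_k,q_k)$, taking finitely many values, that satisfy \eqref{eq:chain} with $x_k=y_k=(b_k,r_k)$, and $g_0g=gh$. The sequence $q_k=p^kq_0$ is bounded, so it is zero. Hence $a_k\in I$ and $a_{k-1}=F_{r_k}(a_k)$ for $k\ge1$. Applying Lemma~\ref{lem:uniform} to the finitely many values of $(a_k)$ shows that every $a_k$ lies in $K$. Thus $a_1\in I\cap K=0$, and so $a_0=0$ and $h=1$.

It remains to bound the dimension. For $\xi=\cdots x_2x_1$ with $x_k=(b_k,r_k)$ put
\[
\rho(\xi)=\sum_{k\ge1}p^{-k}r_k\in\mathbb{R}^d/\Z^d.
\]
If $g_k=(a_k,q_k)$ and $y_k=(b_k',r_k')$ are as in \eqref{eq:chain}, then $r_k-r_k'=pq_{k-1}-q_k$. Therefore $\sum_kp^{-k}(r_k-r'_k)=q_0\in\Z^d$, and $\rho$ induces a continuous map $\cJ\to\mathbb{R}^d/\Z^d$.

Fix a digit sequence $(r_k)$ and let $Z\subset X^{-\omega}$ be the set of words with these digits. We identify $Z$ with the profinite group $\prod_{k\ge1}B$. If two words of $Z$ satisfy \eqref{eq:chain}, then $q_k=0$ for all $k$, as above. By \eqref{eq:recursion}, the relation \eqref{eq:chain} then reads
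\[
b'_k-b_k=\beta(a_k),\qquad a_{k-1}=F_{r_k}\bigl(a_k-\beta(a_k)\bigr).
\]
So the equivalence relation on $Z$ is translation invariant. Its classes are the cosets of a subgroup $Z_0$, which is closed since $\cJ$ is Hausdorff. The image of $Z$ in $\cJ$ is therefore homeomorphic to the profinite group $Z/Z_0$.

A point of the torus has at most $2^d$ digit sequences. Hence each fiber of $\cJ\to\mathbb{R}^d/\Z^d$ is a finite union of compact zero-dimensional sets, and is zero-dimensional. A continuous map of compact metric spaces with zero-dimensional fibers cannot lower dimension \cite[Theorem VI 7]{HW}. Thus $\dim\cJ\le d$.
\end{proof}

\begin{Corollary}\label{cor:img}
With the hypotheses of Theorem~{\rm\ref{thm:lift}}, $A\rtimes\Z^d$ is the iterated monodromy group of a locally expanding self-covering of the compact, connected, locally connected metric space $\cJ$.
\end{Corollary}

\begin{proof}
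Theorem~\ref{thm:lift} verifies the hypotheses of (N2).
\end{proof}

\section{Finiteness properties of contracting groups}
\label{sec:finiteness}

We now construct lifting systems for which $A\rtimes\Z^d$ is of type $\mathrm{F}_d$. We then show that one more degree of finiteness forces any contracting group with a $d$-dimensional limit space to have polynomial growth.

Recall that $G$ is \emph{of type $\mathrm{F}_n$} if it has a classifying space with finite $n$-skeleton. Thus type $\mathrm{F}_2$ means finitely presented. It is \emph{of type $\FP_n$} if the trivial module $\Z$ has a free resolution over $\Z G$ that is finitely generated in degrees at most $n$. Type $\mathrm{F}_n$ implies type $\FP_n$, type $\FP_1$ means finitely generated, and both properties pass to and from subgroups of finite index. We write $\cd$ for cohomological dimension.Fix $d\ge1$, a prime $p\ge d$, and distinct $\alpha_1,\dots,\alpha_d\in\F_p$. Put
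\[
f=\prod_{i=1}^d(t-\alpha_i),\qquad A=\F_p[t,f^{-1}],\qquad T^qa=a\prod_{i=1}^d(t-\alpha_i)^{q_i}.
\]
The module $A$ is generated by $1$. Every $a\in\F_p(t)$ can be written uniquely as $a=\sum_{i=0}^{p-1}a_i^pt^i$ with $a_i\in\F_p(t)$, and the \emph{Cartier operator} is $C(a)=a_{p-1}$. It is additive and
\begin{equation}\label{eq:cartier}
C(b^pa)=b\,C(a),\qquad C(t^{p-1-i}a)=a_i .
\end{equation}
It sends a polynomial $\sum_jc_jt^j$ to $\sum_jc_{pj+p-1}t^j$. For $m\ge0$ let
\[
K_m=\{P/f^m: P\in\F_p[t],\ \deg P\le m(d+1)\}.
\]
These finite subgroups increase with $m$, and their union is $A$. Finally, choose an irreducible polynomial $\pi\in\F_p[t]$ of degree greater than $2d+2$.

\begin{Lemma}\label{lem:cartier}
The quadruple $(A,C,K_2,\pi A)$ is a lifting system.
\end{Lemma}

\begin{proof}
Since $C(P/f^{pm})=C(P)/f^m$ and $\deg C(P)\le(\deg P)/p$, we have $C(K_{pm})\subset K_m$. So $C$ maps $A$ to itself, and \eqref{eq:C} follows from \eqref{eq:cartier}. For $r\in W$ we have $T^{-r}K_m\subset K_{m+p-1}$. If $m\ge3$, then $m+p-1\le p(m-1)$, and therefore
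\[
F_r(K_m)\subset K_{m-1}.
\]
This shows that $F_r(K_2)\subset F_r(K_3)\subset K_2$, and it proves (a).

The elements $(t-\alpha_1)^{-i}$, $0\le i<p$, form a basis of $\F_p(t)$ over its subfield of $p$th powers. So if $F_r(a)=0$ for all $r$, then $C(ba)=0$ for all $b\in\F_p(t)$. As $C(t^{p-1})=1$, this forces $a=0$, which is (b).

The quotient $A/\pi A\cong\F_p[t]/(\pi)$ is finite, and $\pi A\cap K_2=0$ by the choice of $\deg\pi$. Write $\pi=\sum_i\pi_i^pt^i$ with $\pi_i\in\F_p[t]$. By \eqref{eq:cartier}, $C(\pi A)$ is an ideal of $A$ containing every $\pi_i$. These polynomials have no nonconstant common factor, since its $p$th power would divide $\pi$. Hence $C(\pi A)=A$, and (c) holds.
\end{proof}

\begin{Theorem}\label{thm:example}
The group $G_d=\F_p[t,f^{-1}]\rtimes\Z^d$ is a self-replicating contracting group of type $\mathrm{F}_d$ and of exponential growth. It is the iterated monodromy group of a locally expanding self-covering of a compact, connected, locally connected metric space. In particular, $G_2$ is a finitely presented contracting group that is not virtually nilpotent.
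\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:cartier}, Theorem~\ref{thm:lift} and Corollary~\ref{cor:img} apply. The elements $(1,0)$ and $(0,e_1)$ generate the lamplighter group $\F_p\wr\Z$, so $G_d$ has exponential growth.

Bux \cite[Theorem A]{Bux} proved that if $S$ is a nonempty finite set of places of a global function field, then the group of $S$-integral points of a Borel subgroup of a Chevalley group is of type $\mathrm{F}_{|S|-1}$. Our ring $A$ is the ring of $S$-integers of $\F_p(t)$ for $S=\{\alpha_1,\dots,\alpha_d,\infty\}$. Hence the upper triangular subgroup of $\mathrm{SL}_2(A)$ is of type $\mathrm{F}_d$. This subgroup is $A\rtimes A^\times$, where $A^\times\cong\F_p^\times\times\Z^d$ and a unit acts as multiplication by its square. Both it and $G_d$ contain $A\rtimes2\Z^d$ with finite index, so $G_d$ is of type $\mathrm{F}_d$.
\end{proof}

We turn to the converse. Let $G$ be any contracting group, and suppose that $\dim\cJ\le d$, where now $d\ge0$.

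\begin{Lemma}\label{lem:nerve}
There are a $G$-invariant open cover $\cV$ of $\cX$ and an integer $n_0$ such that the nerve $Y$ of $\cV$ has dimension at most $d$ and $\St(n_0)$ acts freely on the set of simplices of $Y$.
\end{Lemma}

\begin{proof}
The action on $\cX$ is proper. So each $z\in\cX$ has a finite stabilizer $G_z$ and an open $G_z$-invariant neighborhood $U_z$ with $U_zg\cap U_z=\varnothing$ for $g\notin G_z$. The images of these neighborhoods cover $\cJ$. Refine this cover to a finite open cover $\{O_i\}$ in which no point lies in more than $d+1$ members. Choose $z_i$ such that the image of $U_{z_i}$ contains $O_i$, and let $V_i$ be the part of $U_{z_i}$ lying over $O_i$.

Let $\cV$ be the family of sets $V_ig$, indexed by the pairs $(i,G_{z_i}g)$. For fixed $i$ these sets partition the preimage of $O_i$. Hence $\dim Y\le d$, and the vertices of a simplex have distinct indices $i$. An element that preserves a simplex therefore fixes its vertices, and so it is conjugate into some $G_{z_i}$. Since the action on $X^*$ is faithful, some $\St(n_0)$ meets each of the finitely many finite groups $G_{z_i}$ trivially. Being normal, it also meets their conjugates trivially.
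\end{proof}

Fix $\xi\in X^{-\omega}$. The next lemma says that bounded subsets of $G$ become small in $\cX$ when they are viewed at a deep enough level.

\begin{Lemma}\label{lem:small}
For every finite set $S\subset G$ there is $n$ such that, for all $v\in X^n$ and $h\in G$, the set
\[
\{[\xi\,s(v),\,s|_v\,h]: s\in S\}
\]
is contained in a member of $\cV$.
\end{Lemma}

\begin{proof}
As $\cV$ is invariant, we may take $h=1$. Suppose that for each $n$ the conclusion fails for some $v_n\in X^n$. Let $v_{n,k}$ be $v_n$ with its last $k$ letters deleted. For fixed $k$ and large $n$ we have $s|_{v_{n,k}}\in\cN$. After passing to a diagonal subsequence we may assume that $\xi v_n\to\eta$, that $\xi\,s(v_n)\to\eta_s$, and that $s|_{v_{n,k}}$ is eventually equal to some $g_{s,k}\in\cN$, for every $s\in S$ and $k\ge0$.

The sequence $(g_{s,k})_k$ satisfies \eqref{eq:chain} for the words $\eta$ and $\eta_s$. Therefore
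\[
[\xi\,s(v_n),\,s|_{v_n}]\longrightarrow[\eta_s,g_{s,0}]=[\eta,1]\qquad\text{for all } s\in S.
\]
A member of $\cV$ containing $[\eta,1]$ contains all these points for large $n$, which is a contradiction.
\end{proof}

\begin{Proposition}\label{prop:cd}
Suppose that $G$ is of type $\FP_{d+1}$. Then there are integers $n\le n_1$ with the following property.
\begin{enumerate}
\item[$(*)$] If $u\in X^n$ and the map $g\mapsto g|_u$ is injective on a subgroup $\Lambda\le\St(n_1)$, then $\cd\Lambda\le d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We denote barycentric subdivision by a prime and oriented simplicial chains by $\mathcal{C}_*$. For a finite set $S\subset G$ containing $1$, let $\Delta_S$ be the simplicial complex whose simplices are the nonempty subsets of the sets $Sg$, $g\in G$. The group $G$ acts on it on the right. The directed union $\Delta$ of these complexes is the full simplex on $G$, which is contractible.

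Let $P_*\to\Z$ be a free resolution by right $\Z G$-modules, finitely generated in degrees at most $d+1$. There is an augmentation preserving $G$-chain map $P_*\to\mathcal{C}_*(\Delta')$. By finite generation it restricts to
\begin{equation}\label{eq:first}
P_{\le d+1}\longrightarrow\mathcal{C}_*(\Delta_S')
\end{equation}
for some $S$. Choose $n$ for this $S$ by Lemma~\ref{lem:small}, and put $n_1=n+n_0$.

Let $u$ and $\Lambda$ be as in $(*)$, and let $\lambda\in\Lambda$ act on $\cX$ and $Y$ through $\lambda|_u$. The homomorphism $\lambda\mapsto\lambda|_u$ is injective and takes values in $\St(n_0)$. By Lemma~\ref{lem:nerve}, $\mathcal{C}_*(Y')$ is a complex of free $\Z\Lambda$-modules that vanishes above degree $d$.

Define $\psi\colon G\to\cX$ by $\psi(g)=[\xi\,g(u),g|_u]$. Then $\psi(g\lambda)=\psi(g)\,\lambda|_u$ for $\lambda\in\Lambda$. Moreover, $\psi(sg)=[\xi\,s(v),s|_v\,h]$ with $v=g(u)$ and $h=g|_u$. By Lemma~\ref{lem:small}, for each simplex $\tau$ of $\Delta_S$ the members of $\cV$ that contain $\psi(\tau)$ form a nonempty simplex of $Y$. This assignment reverses inclusions and is $\Lambda$-equivariant, so it defines a $\Lambda$-equivariant simplicial map $\Delta_S'\to Y'$.

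The complex $P_*$ is also a free resolution over $\Z\Lambda$. Since $\mathcal{C}_*(Y')$ is free, there is an augmentation preserving $\Lambda$-chain map $\mathcal{C}_*(Y')\to P_*$. Together with \eqref{eq:first} we obtain
\[
\theta\colon P_{\le d+1}\longrightarrow\mathcal{C}_*(\Delta_S')\longrightarrow\mathcal{C}_*(Y')\longrightarrow P_* .
\]
This chain map preserves the augmentation and is zero in degree $d+1$. The usual comparison argument gives $\Lambda$-maps $h_j\colon P_j\to P_{j+1}$, for $0\le j\le d+1$, with $\mathrm{id}-\theta=\partial h_j+h_{j-1}\partial$ on $P_j$, where $h_{-1}=0$.

If $M$ is a $\Z\Lambda$-module and $c\colon P_{d+1}\to M$ is a cocycle, then $c=c(\mathrm{id}-\theta)=(ch_d)\partial$ is a coboundary. Hence $H^{d+1}(\Lambda;M)=0$ for every $M$, that is, $\cd\Lambda\le d$.
\end{proof}

\begin{Theorem}\label{thm:nilpotent}
Let $G$ be a contracting group whose limit space has covering dimension at most $d$. If $G$ is of type $\FP_{d+1}$, then $G$ is virtually nilpotent.
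\end{Theorem}

\begin{proof}
Let $n$ and $n_1$ be as in Proposition~\ref{prop:cd}. We first note that $\St(n_1)$ is torsion-free. Indeed, by faithfulness an element of prime order in $\St(n_1)$ has a nontrivial section at some $u\in X^n$. The section map at $u$ is then injective on a nontrivial finite cyclic group, which contradicts $(*)$.

Let $m\ge n_1$. Taking sections embeds $\St(m)$ in $G^{X^m}$. Choose a minimal subset $M\subset X^m$ for which the homomorphism
\[
\St(m)\to G^M,\qquad g\mapsto(g|_y)_{y\in M},
\]
is still injective. We claim that $|M|\le\kappa:=d\,|X|^n$.

By minimality, for each $y\in M$ there is $k_y\ne1$ in $\St(m)$ whose sections at $M\setminus\{y\}$ are trivial. The elements $k_y$ have infinite order, and their images lie in distinct factors of $G^M$. So they form a basis of a free abelian group. Fix $u\in X^n$ and let $\Lambda$ be generated by those $k_y$ for which $y$ begins with $u$. An element $\lambda\in\Lambda$ is determined by its sections at these words $y$, and hence by $\lambda|_u$. By $(*)$ the rank of $\Lambda$ is at most $d$. Summing over $u$ proves the claim.

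The subgroup
\[
E=\{g\in G: g(y)=y\text{ and }g|_y=1\text{ for all }y\in M\}
\]
meets $\St(m)$ trivially, so it is finite. It therefore meets the torsion-free group $\St(n_1)$ trivially, and $|E|\le e:=[G:\St(n_1)]$. If $g(y)=g'(y)$ and $g|_y=g'|_y$ for all $y\in M$, then $g^{-1}g'\in E$. Thus the map
\begin{equation}\label{eq:code}
G\to(X^m\times G)^M,\qquad g\mapsto\bigl(g(y),g|_y\bigr)_{y\in M},
\end{equation}
is at most $e$-to-one. Neither $e$ nor $\kappa$ depends on $m$.

The group $G$ is finitely generated. Let $R$ be a finite symmetric generating set containing $\cN$ and $1$. Choose $k\ge1$ such that the sections of all elements of $R^2$ at words of length $k$ lie in $R$. Grouping factors in pairs and using induction, we see that the sections of elements of $R^{2^j}$ at words of length $jk$ lie in $R$. When $m=jk\ge n_1$, the map \eqref{eq:code} gives
\[
|R^{2^j}|\le e\,\bigl(|X|^{jk}\,|R|\bigr)^{\kappa}.
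\]
The right-hand side is a constant times a fixed power of $2^j$. So $G$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gro}.
\end{proof}

\begin{Corollary}\label{cor:infty}
Every contracting group of type $\FP_\infty$ is virtually nilpotent.
\end{Corollary}

\begin{proof}
By (N1), Theorem~\ref{thm:nilpotent} applies with some finite $d$.
\end{proof}

\begin{Corollary}\label{cor:sharp}
The limit space of $G_d$ has dimension exactly $d$. For no $d\ge1$ can type $\FP_{d+1}$ be replaced by type $\mathrm{F}_d$ in Theorem~{\rm\ref{thm:nilpotent}}.
\end{Corollary}

\begin{proof}
The dimension is at most $d$ by Theorem~\ref{thm:lift}. Since $G_d$ is of type $\mathrm{F}_d$ and is not virtually nilpotent, Theorem~\ref{thm:nilpotent} excludes dimension at most $d-1$.
\end{proof}

\section{Examples}
\label{sec:examples}

We describe the finitely presented group $G_2$ by explicit formulas. A second example shows that finite presentability comes from the choice of the fiber and is not automatic for lifting systems.

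\begin{Example}
Take $p=d=2$, $\alpha_1=0$ and $\alpha_2=1$. Then $A=\F_2[t,t^{-1},(1+t)^{-1}]$, and $G_2$ is generated by $a=(1,0)$, $s_1=(0,e_1)$ and $s_2=(0,e_2)$. It is the exponent two version of Baumslag's group, with presentation (see \cite{Bau,GLSZ})
\[
\bigl\langle a,s_1,s_2\ \big|\ a^2=[s_1,s_2]=[a,s_1as_1^{-1}]=1,\ \ s_2as_2^{-1}=a\,s_1as_1^{-1}\bigr\rangle .
\]
Let $\pi=t^7+t+1$ and let $B$ be the space of polynomials of degree less than $7$. The alphabet $X=B\times\{0,1\}^2$ has $512$ letters.

By \eqref{eq:recursion}, $a$ sends $(b,r)$ to $(b+1,r)$ and has trivial sections. The generator $s_i$ sends $(b,r)$ to $(b',r')$, where $b'\equiv(t-\alpha_i)b\pmod\pi$ and $r'\equiv r+e_i\pmod2$. Its section there is $(\varepsilon F_{r'}(\pi),\,r_ie_i)$, where $\varepsilon$ is the coefficient of $t^6$ in $b$ and
\[
F_{00}(\pi)=t^3+1,\qquad F_{10}(\pi)=\frac1t,\qquad F_{01}(\pi)=\frac{t^3}{1+t},\qquad F_{11}(\pi)=\frac{t^4+t+1}{t(1+t)}.
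\]
The limit space is two-dimensional. It carries an expanding self-covering of degree $512$, which the map $\rho$ semiconjugates to the doubling map of the torus.
\end{Example}

\begin{Example}
Let $A=\F_p[\Z^d]$, with basis $\{\delta_q\}$. Put $C(\delta_{pq})=\delta_q$, and $C(\delta_q)=0$ for $q\notin p\Z^d$. Let $K$ be spanned by the $\delta_q$ with $q\in\{-1,0\}^d$, and let $I$ be the kernel of the map $A\to\F_p[(\Z/(p+1)\Z)^d]$.

The vector $F_r(\delta_q)$ equals $\delta_{(q-r)/p}$ if $q\equiv r\pmod p$ and is zero otherwise. This gives (a), (b) and the invariance of $K$. Clearly $I\cap K=0$, and the submodule $C(I)$ contains $C(\delta_0-\delta_{(p+1)e_1})=\delta_0$. So Theorem~\ref{thm:lift} applies to the wreath product $\F_p\wr\Z^d$, which is not finitely presented. For $p\ge d$ it has $G_d$ as a quotient.
\end{Example}

All of our finitely presented examples are metabelian and have torsion. We do not know whether there are torsion-free or weakly branch examples that are not virtually nilpotent.

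\end{document}
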